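# Constant-Time Max Flow Queries in Planar Digraphs after Subquadratic Preprocessing

Claude

*Autonomous unpublished manuscript*

**Abstract**

Łącki, Nussbaum, Sankowski and Wulff-Nilsen asked in 2012 whether an $n$-vertex planar digraph can be preprocessed in $o(n^2)$ time so that any max $st$-flow value can be returned in constant time. We show that for unit capacities this is possible, with deterministic $O(n^{1.99})$ preprocessing. The preprocessing remains truly subquadratic for integer capacities up to $n^{0.01}$. The best published oracle with subquadratic preprocessing spends roughly $n^{3/4}$ time per query, even for unit capacities.

For all polynomially bounded integer capacities, $O(n^{1.99})$ preprocessing gives constant-time answers with relative error at most $n^{-1/192}$. We also obtain all-pairs arc connectivities of a planar digraph in optimal $O(n^2)$ time.

These results rest on a structural theorem. Seen from $b$ terminals on one face, and with flow values measured at $K$ levels of precision, a plane digraph has only $\mathrm{poly}(b,K)$ different kinds of sinks, regardless of its size. Exact constant-time queries for large capacities remain open.

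## 1 Introduction

A *max flow oracle* for a capacitated graph returns, for any given source $s$ and sink $t$, the value $\lambda(s,t)$ of a max $st$-flow. For undirected planar graphs, Borradaile, Sankowski and Wulff-Nilsen [1] achieved constant query time after near-linear preprocessing. Their oracle is a Gomory-Hu tree, which exists because an undirected graph has at most $n-1$ distinct max flow values.

Digraphs have no such tree. Łącki, Nussbaum, Sankowski and Wulff-Nilsen [13] showed that a planar digraph can have $\Theta(n^2)$ distinct max flow values. They computed the values from one source to all sinks in $O(n\log^3 n)$ time, and hence the whole table in $O(n^2\log^3 n)$ time. They asked whether constant-time queries are possible after $o(n^2)$ preprocessing, and whether the table can be filled in $O(n^2)$ time.

Fast queries have been known only for very small flow values. Testing $\lambda(s,t)\ge 1$ is the reachability problem, solved by Thorup [19] and, optimally, by Holm, Rotenberg and Thorup [9]. Italiano, Karczmarz and Parotsidis [10] gave a near-optimal oracle for testing $\lambda(s,t)\ge 2$ in unweighted graphs.

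The first nontrivial oracles beyond that are due to Karczmarz [11]. For polynomially bounded integer capacities and any $r\le n$, he obtains $\tilde O(nr)$ preprocessing and $\tilde O(n^{3/2}/r^{3/4})$ query time. He also gives an approximate oracle with near-linear preprocessing and $\tilde O(n^{3/4})$ query time. There has since been much progress on planar distance oracles [17] and on dynamic min cuts in undirected planar graphs [5]. For directed cuts, however, we know of no published oracle with subquadratic preprocessing and query time polynomially below $n^{3/4}$, even for unit capacities or constant-factor approximation.

We bring the query time down to a constant. If the capacities are integers with sum $C$, we answer every query exactly after $\tilde O(n^{2-1/96}+Cn^{1-1/96})$ preprocessing (Theorem 3). This settles both questions of [13] for unit capacities, and more generally for integer capacities up to $n^{0.01}$.

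For arbitrary polynomially bounded integer capacities, $\tilde O(n^{2-1/96})$ preprocessing gives relative error at most $n^{-1/192}$, and exact answers whenever $\lambda(s,t)\le n^{1/96}$ (Theorem 4). We do not obtain exact answers for large flow values in graphs with large capacities, so that case of the questions remains open.

Our plan is borrowed from the distance oracle of Fredslund-Hansen, Mozes and Wulff-Nilsen [7]. They divide the graph into small pieces, sort the vertices outside each piece into few classes, and tabulate the answers once per class. Their classes are the distance patterns of Li and Parter [14], who counted them by excluding an alternating configuration and applying the Sauer-Shelah lemma.

For flows no such bound was known. A sink is not an endpoint of the dual paths that form a cut. It is an obstacle that they must pass on a prescribed side, so its effect on a piece with $b$ boundary edges is described by $\Theta(b^2)$ numbers, one for each interval of the boundary.

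We prove two facts about these numbers. First, the largest difference between two comparable sinks occurs on one of at most $2b$ *critical* intervals. Second, on the critical intervals the difference cannot alternate in sign. Together these bound the number of classes. The first fact also lets us find the class of a sink in time sublinear in the size of the piece, which is what makes the preprocessing subquadratic.

Section 2 collects the tools. Section 3 proves the structural theorem and describes the oracle, and Section 4 shows how to build it quickly. Section 5 derives the exact and approximate results, and Section 6 lists open problems.

## 2 Preliminaries

Let $G=(V,E)$ be a simple plane digraph with nonnegative integer capacities $c$ bounded by $n^{O(1)}$. We work in the word RAM, and $\tilde O$ hides polylogarithmic factors.

By adding arcs of capacity zero, we assume that $G$ is connected and contains the reverse of each arc. An arc and its reverse form an *edge*. We replace each vertex of degree above three by a path whose arcs have capacity larger than the total capacity. The graph then has maximum degree three and $O(n)$ vertices, and the flow values are unchanged. Paths and components in primal graphs ignore directions and capacities.

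### 2.1 Flows and Cuts

For a vertex set $T$, let $c(T)$ be the capacity of the arcs entering $T$. This function is submodular, and $\lambda(s,t)=\min\{c(T): t\in T,\ s\notin T\}$. A *flow assignment* is an antisymmetric real function $f$ on the arcs. It is *feasible* if $f\le c$.

The dual arc $e^*$ of an arc $e$ leads from the face on the right of $e$ to the face on its left. We use the following standard form of planar duality; see Miller and Naor [16]. It is also the basis of the oracles in [11].

**Fact 1.** *Let $f_0$ be a flow assignment in a connected plane graph, and give each $e^*$ the length $c(e)-f_0(e)$. The assignments that have the same net inflow as $f_0$ at every vertex are exactly those of the form*
$$f(e)=f_0(e)+\pi(\mathrm{head}(e^*))-\pi(\mathrm{tail}(e^*)),$$
*where $\pi$ is a function on the faces. One of them is feasible if and only if the dual has no negative cycle. In that case, the maximum of $\pi(v)-\pi(u)$ over the feasible ones is the dual distance from $u$ to $v$.*

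A set family *shatters* a set $Y$ if every subset of $Y$ is the intersection of $Y$ with a member of the family.

**Fact 2** (Sauer-Shelah [18]). *A family of subsets of an $m$-element set that shatters no four elements has $O(m^3)$ members.*

### 2.2 Pieces and Recursive Decomposition

A *piece* is a vertex set $A$ that induces a connected subgraph. An edge is *inner* to $A$ if both its ends lie in $A$, and is a *boundary edge* of $A$ if exactly one does. Let $N(A)$ be the set of faces incident both to a vertex in $A$ and to a vertex outside $A$. Every such face is incident to a boundary edge, so $|N(A)|$ is at most twice the number of boundary edges.

The next lemma is Frederickson's division [6], carried out so that the pieces stay connected. It uses the following theorem of Miller [15]. Take a 2-connected plane multigraph with $m$ vertices, faces of size at most three, and nonnegative face weights none of which exceeds $2/3$ of the total. Then in linear time one can find a simple cycle of $O(\sqrt m)$ edges with at most $2/3$ of the weight on either side.

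**Lemma 1.** *There is a constant $\Gamma$ with the following property. Let $\rho\le n$ be a sufficiently large integer, let $R_i=\rho\Gamma^i$, and let $L$ be the least index with $R_L\ge|V|$. In $\tilde O(n)$ time one can compute partitions $\mathcal P_0,\dots,\mathcal P_L=\{V\}$ of $V$ into pieces, each refining the next. The partition $\mathcal P_i$ has $O(n/R_i)$ pieces. Each of them has at most $R_i$ vertices and $O(\sqrt{R_i})$ boundary edges, and for $i\ge1$ it is the union of $O(1)$ pieces of $\mathcal P_{i-1}$, its children.*

*Proof.* Suppose the vertices of a piece $A$ have total weight $w$ and none weighs more than $w/4$. We claim that $A$ can be split into two pieces, each of weight at least $w/4$, by cutting at most $a\sqrt{|A|}$ edges, where $a$ is a constant.

If some bridge of $G[A]$ gives such a split, we use it. Otherwise, orient each bridge towards its heavier side and take a 2-edge-connected component $B$ that no bridge leaves. Each part hanging from $B$ weighs less than $w/4$. Since degrees are at most three, $B$ is not a single vertex, $B$ is 2-connected, and each of its vertices carries at most one hanging part. Move the weight of each part to its point of attachment and apply Miller's theorem to the dual of $B$. A simple dual cycle splits $B$ into two connected sets, which proves the claim.

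To divide $A\in\mathcal P_{i+1}$, put $R=R_i$. First split with unit weights until all sets have at most $R$ vertices. This produces $O(1+|A|/R)$ sets and cuts $O(|A|/\sqrt R)$ edges. Next, while some set has more than $32a\sqrt R$ boundary edges, split it, weighting each vertex by its number of boundary edges. Each such split lowers $\sum\max\{0,\beta-4a\sqrt R\}$ by at least $2a\sqrt R$, where $\beta$ ranges over the boundary sizes of the current sets.

Hence $A$ gets $O(|A|/R+\sqrt\Gamma)$ children, with a hidden constant independent of $\Gamma$. It follows that $|\mathcal P_i|=O(n/R_i+\sqrt\Gamma\,|\mathcal P_{i+1}|)$. For a large enough constant $\Gamma$, induction gives $|\mathcal P_i|=O(n/R_i)$. □

We regard single vertices as the children of the pieces of $\mathcal P_0$. Throughout, we take $\rho=\lceil n^{1/24}\rceil$ and fix a level $j$ with $r:=R_j=\Theta(\rho^3)=\Theta(n^{1/8})$.

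### 2.3 Dense Distance Dual Graphs

Let $E'$ be a set of edges whose dual arcs have been given lengths, and let $N$ be a set of faces. The *dense distance dual graph* (DDG) of $E'$ on $N$ records the distances between the faces of $N$ when only arcs dual to $E'$ are used; compare [4, 13]. If these arcs contain a negative cycle, the DDG records only that fact.

The algorithm of Fakcharoenphol and Rao [4] finds single-source distances or a negative cycle in a planar graph in near-linear time. So a DDG can be computed directly in $\tilde O((|E'|+|N|)|N|)$ time. Two DDGs can also be glued together.

**Lemma 2.** *Let $A$ be a piece. Let $E_2$ be a set of edges inner to $A$, and let $E_1$ be a set of edges that are not. Let $N_1,N_2\supseteq N(A)$, where every face of $N_1$ touches a vertex outside $A$ and every face of $N_2$ touches a vertex of $A$. From the DDGs of $E_1$ on $N_1$ and of $E_2$ on $N_2$, the DDG of $E_1\cup E_2$ on $N_1\cup N_2$ can be computed in $O(|N_1\cup N_2|^2\,|N(A)|)$ time.*

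*Proof.* The two dual subgraphs meet only in $N(A)$, so a path or cycle can pass from one to the other only there. Run the Floyd-Warshall algorithm on the union of the two DDGs, using only the faces of $N(A)$ as intermediate vertices. □

## 3 Classes of Sinks

Fix integers $K,\gamma\ge1$, and define the *rounded flow value*
$$\bar\lambda(s,t)=\gamma\cdot\min\{K,\lfloor\lambda(s,t)/\gamma\rfloor\}.$$
Fix also a piece $Q\ne V$ with $b$ boundary edges. In this section we divide the sinks outside $Q$ into $\mathrm{poly}(b,K)$ classes, such that the sources in $Q$ can hardly tell two sinks of one class apart.

### 3.1 Cuts Outside a Piece

Let $G/Q$ be the plane graph obtained by contracting a spanning tree of $Q$ to a vertex $z$ and deleting the loops. Remove a small open disk around $z$. What remains is drawn in a closed disk, and the $b$ boundary edges end on its boundary circle in $b$ new vertices. We call these *terminals* and number them cyclically by $X=\mathbb Z/b\mathbb Z$. Join consecutive terminals along the circle by edges of capacity zero, and call the resulting graph $H$.

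For $t\notin Q$, let $\mu_t$ be the largest number in $M=\{0,\gamma,\dots,K\gamma\}$ such that $\mu_t$ units of flow can be sent from $z$ to $t$ in $G/Q$. We only ever compare sinks with a common value $\mu_t=\mu$. For such a sink $t$, every terminal-free set $T\ni t$ has $c(T)\ge\mu$.

For $T\subseteq V(H)$ and $\sigma\subseteq X$, define
$$c_t(T)=c(T)+\mu\cdot[t\notin T],\qquad F_t(\sigma)=\min_{T\cap X=\sigma}c_t(T),\qquad F_0(\sigma)=\min_{T\cap X=\sigma}c(T).$$
The function $c_t$ is submodular. A set attaining $F_t(\sigma)$ is called *$(t,\sigma)$-optimal*. The *gain* of $\sigma$ is
$$g_t(\sigma)=F_0(\sigma)+\mu-F_t(\sigma).$$
It lies in $[0,\mu]$, and $g_t(\emptyset)=0$.

The function $F_t$ determines how $t$ looks from $Q$. For $W\subseteq Q$, let $c_Q(W)$ be the capacity of the arcs from $Q\setminus W$ to $W$, and let $\sigma_W$ be the set of terminals whose boundary edge has its end in $W$. Then for every $s\in Q$,
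$$\min\{\lambda(s,t),\mu\}=\min_{T\subseteq V\setminus\{s\}}\bigl(c(T)+\mu\cdot[t\notin T]\bigr)=\min_{W\subseteq Q\setminus\{s\}}\bigl(c_Q(W)+F_t(\sigma_W)\bigr).\tag{1}$$

For two sinks $t,t'$ we write $D=F_t-F_{t'}=g_{t'}-g_t$.

**Lemma 3.** *Let $T$ be $(t,\sigma)$-optimal.*

*(a) If $\sigma\subseteq\tau$, then $g_t(\sigma)\le g_t(\tau)$.*

*(b) If $g_t(\sigma)>0$, then $T$ contains a path from $t$ to a terminal.*

*(c) If $D(\sigma)<0$, then $T$ contains a path from $t$ to a terminal, and $H-T$ contains a path from $t'$ to a terminal.*

*Proof.* (a) Let $U$ attain $F_0(\tau)$. Submodularity gives $c_t(T\cup U)+c(T\cap U)\le c_t(T)+c(U)$. Hence $F_t(\tau)+F_0(\sigma)\le F_t(\sigma)+F_0(\tau)$.

(b) If $t\notin T$, then $c_t(T)\ge F_0(\sigma)+\mu$. If $t$ lies in a terminal-free component $Z$ of $H[T]$, then $c(T)=c(Z)+c(T\setminus Z)\ge\mu+F_0(\sigma)$. In both cases $g_t(\sigma)=0$.

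(c) We have $g_t(\sigma)>g_{t'}(\sigma)\ge0$, so (b) gives the first path. If $t'\in T$, then $c_{t'}(T)\le c_t(T)$. If $t'$ lies in a terminal-free component $Z$ of $H-T$, then $c_{t'}(T\cup Z)=c(T\cup Z)\le c(T)$. Both contradict $D(\sigma)<0$. □

The next lemma is an uncrossing argument in which two sinks trade their cuts.

**Lemma 4.** *Let $T$ be $(t,\sigma)$-optimal and let $T'$ be $(t',\tau)$-optimal. If $D(\sigma)<D(\tau)$, then $T\setminus T'$ contains a path from $t$ to a terminal, or $T'\setminus T$ contains a path from $t'$ to a terminal.*

*Proof.* Let $Z$ be the union of the terminal-free components of $H[T\setminus T']$, and define $Z'$ likewise for $H[T'\setminus T]$. Put $U=(T\setminus Z)\cup Z'$ and $U'=(T'\setminus Z')\cup Z$. Then $U\cap X=\sigma$ and $U'\cap X=\tau$.

We claim that $c(U)+c(U')\le c(T)+c(T')$. For each arc, count how many of the two sets it enters before and after the exchange.

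- If one end lies in both or in neither of $T,T'$, the count depends only on the number of sets containing the other end. It is therefore unchanged.
- If both ends lie in $T\setminus T'$, or both lie in $T'\setminus T$, they move together and the count remains zero.
- If one end lies in $T\setminus T'$ and the other in $T'\setminus T$, the count was one and is still at most one.

Suppose that neither path exists. Then $t\in T$ implies $t\in U'$, and $t'\in T'$ implies $t'\in U$. Therefore
$$F_{t'}(\sigma)+F_t(\tau)\le c_{t'}(U)+c_t(U')\le c_t(T)+c_{t'}(T')=F_t(\sigma)+F_{t'}(\tau).$$
This says that $D(\tau)\le D(\sigma)$, a contradiction. □

### 3.2 Intervals Do Not Alternate

An *interval* is a nonempty proper subset of $X$ consisting of consecutive terminals. It is *represented* by an integer range $[x,y]$, which is unique up to shifts by $b$. Its *midpoint* is $(x+y)/2$ modulo $b$, so there are $2b$ possible midpoints. The *core* $I^-$ of an interval $I$ is the possibly empty set represented by $[x+1,y-1]$.

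A family of intervals is *unnested* if no member is contained in the core of another. Distinct members of an unnested family have distinct midpoints, and this orders them cyclically.

Fix two distinct sinks $t,t'$. A *$t$-path* is a path from $t$ to a terminal that avoids $t'$, and a *$t'$-path* is defined symmetrically. We need to keep track of how such paths wind.

**Lemma 5.** *One can assign to every $t$-path and every $t'$-path $q$ an integer $\ell(q)$, congruent modulo $b$ to the terminal where $q$ ends, such that*
$$\ell(q)<\ell(q')<\ell(q)+b$$
*whenever a $t$-path $q$ and a $t'$-path $q'$ are disjoint.*

*Proof.* Draw $H$ in the closed unit disk of $\mathbb C$ with terminal $k$ at $e^{2\pi ik/b}$, and parametrize paths by $[0,1]$. If $w$ lies on the unit circle and $v\ne w$ lies in the disk, then $w-v$ makes an angle less than $\pi/2$ with $w$.

Fix an argument $\alpha$ of $t-t'$. For a $t$-path $q$, follow the argument of $q(u)-t'$ continuously, starting from $\alpha$. Let $\theta(q)$ be the argument of $q(1)$ that lies within $\pi/2$ of the final value. For a $t'$-path $q'$, define $\theta(q')$ in the same way, following the argument of $q'(u')-t$ from $\alpha+\pi$. Set $\ell=b\theta/2\pi$.

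If $q$ and $q'$ are disjoint, then $q(u)-q'(u')$ never vanishes. It therefore has a continuous argument $\Theta(u,u')$ on $[0,1]^2$ with $\Theta(0,0)=\alpha$. By definition, $\Theta(1,0)$ is within $\pi/2$ of $\theta(q)$. Along the side $u=1$, the vector always makes an angle less than $\pi/2$ with $q(1)$. Hence $|\Theta(1,1)-\theta(q)|<\pi/2$. Symmetrically, $|\Theta(1,1)+\pi-\theta(q')|<\pi/2$. Thus $0<\theta(q')-\theta(q)<2\pi$. □

**Lemma 6.** *Let $I_1,J_1,I_2,J_2$ be four members of an unnested family, in this cyclic order. Then $D$ cannot be negative on both $I_1,I_2$ and positive on both $J_1,J_2$.*

*Proof.* Suppose it is. We first choose a representation for each of the four intervals.

Let $I\in\{I_1,I_2\}$, and fix a $(t,I)$-optimal set $T$. By Lemma 3(c), there are a $t$-path in $T$ and a $t'$-path $q'$ in $H-T$. The path $q'$ ends outside $I$, so the open range $(\ell(q')-b,\ell(q'))$ contains exactly one representation $[x,y]$ of $I$. By Lemma 5, every $t$-path in $T$ has its value of $\ell$ in $[x,y]$. Applying Lemma 5 to one of these paths shows that every $t'$-path in $H-T$ has its value in $[y+1,x+b-1]$.

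Similarly, let $J\in\{J_1,J_2\}$, and fix a $(t',J)$-optimal set $T'$. We obtain a representation $[x',y']$ of $J$ such that the $t'$-paths in $T'$ have values in $[x',y']$, and the $t$-paths in $H-T'$ have values in $[y'+1-b,x'-1]$.

Now apply Lemma 4 to $I$ and $J$. There are two cases.

- There is a $t$-path in $T\setminus T'$. Its value lies in both $[x,y]$ and $[y'+1-b,x'-1]$, so $x<x'$ and $y'<y+b$. Since $J\not\subseteq I^-$, it follows that $y\le y'$ and $x'\le x+b$.
- There is a $t'$-path in $T'\setminus T$. Its value lies in both $[x',y']$ and $[y+1,x+b-1]$, so $y<y'$ and $x'<x+b$. Since $I\not\subseteq J^-$, it follows that $x\le x'$ and $y'\le y+b$.

Put $m(I)=(x+y)/2$ and $m(J)=(x'+y')/2$. In both cases $m(I)<m(J)<m(I)+b$, and this holds for all four pairs $(I,J)$. Say $m(I_1)<m(I_2)$. Then $m(J_1)$ and $m(J_2)$ both lie strictly between $m(I_2)$ and $m(I_1)+b$. So $J_1$ and $J_2$ lie on the same one of the two arcs between $I_1$ and $I_2$, contrary to the assumed order. □

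### 3.3 Signatures

Call an interval $I$ *critical* for $t$ if $g_t(I)>0$ and $g_t(I^-)=0$. By Lemma 3(a), an interval is critical exactly when it is the shortest interval of positive gain with its midpoint. So there are at most $2b$ critical intervals, and they form an unnested family. They also determine which intervals have positive gain, and are determined by that information.

Let $\eta=\gamma/b$. The *signature* of $t$ consists of $\mu_t$, the critical intervals of $t$, and the number $\lceil g_t(I)/\eta\rceil$ for each critical interval $I$.

**Lemma 7.** *There are $O(b^{12}K^4)$ distinct signatures.*

*Proof.* Fix one of the $K+1$ values of $\mu$. Consider the sets $\{I:g_t(I)>0\}$, on the ground set of fewer than $b^2$ intervals. Suppose that they shatter four intervals. By Lemma 3(a), none of the four contains another, so they are unnested. Some sink $t$ has positive gain on exactly the first and third in cyclic order, and some sink $t'$ on exactly the second and fourth. This contradicts Lemma 6. By Fact 2, there are $O(b^6)$ possible families of critical intervals.

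Fix such a family as well. The rest of the signature is determined by the set
$$\{(I,k): I\text{ critical},\ 1\le k\le bK,\ g_t(I)>k\eta\},$$
whose ground set has at most $2b^2K$ elements. Four shattered pairs would have four distinct intervals, and alternating choices would again contradict Lemma 6. So there are $O(b^6K^3)$ such sets. □

The next lemma is a maximum principle: the extreme values of $D$ occur on critical intervals.

**Lemma 8.** *If $t$ and $t'$ have the same signature, then $|D(I)|<\eta$ for every interval $I$.*

*Proof.* By symmetry it suffices to bound $D$ from below. Suppose that its minimum over all intervals is negative, and let $I$ be a shortest interval attaining it. Then $g_t(I)>0$. If $I$ is critical, equality of the signatures gives $D(I)>-\eta$, and we are done.

Suppose that $I$ is not critical. Then $I^-$ is an interval of positive gain for $t$, and hence also for $t'$. Let $x$ and $y$ be the two end terminals of $I$. Let $T$ be $(t,I)$-optimal, and let $T_0'$ be $(t',I^-)$-optimal.

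By submodularity, the union of $T_0'$ with a $(t',I\setminus\{x\})$-optimal set is again $(t',I\setminus\{x\})$-optimal. Call this union $T_x'$. The choice of $I$ gives $D(I)<D(I\setminus\{x\})$, so Lemma 4 applies to $T$ and $T_x'$. The set $T_x'\setminus T$ has no terminal, and the only terminal of $T\setminus T_x'$ is $x$. Hence $t$ is joined to $x$ inside $T\setminus T_x'\subseteq T\setminus T_0'$. In the same way, $t$ is joined to $y$ inside $T\setminus T_0'$. So $T\setminus T_0'$ contains a path from $x$ to $y$.

On the other hand, $t'$ is joined to $I^-$ inside $T_0'$ by Lemma 3(b), and to $X\setminus I$ inside $H-T$ by Lemma 3(c). This gives a path from $I^-$ to $X\setminus I$ that avoids $T\setminus T_0'$. The two paths are disjoint and their ends interleave on the boundary of the disk, which is impossible. □

It remains to pass from intervals to arbitrary sets of terminals. The underlying decomposition of a cut into interval cuts is familiar from planar cut sparsifiers [2, 12].

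**Lemma 9.** *If $t$ and $t'$ have the same signature, then $|D(\sigma)|<\gamma$ for every $\sigma\subseteq X$.*

*Proof.* By symmetry it suffices to show that $F_{t'}(\sigma)<F_t(\sigma)+\gamma$. This is clear if $g_t(\sigma)=0$. Otherwise let $T$ be $(t,\sigma)$-optimal. By Lemma 3(b), the component $Z$ of $t$ in $H[T]$ contains a terminal. Let $Y_1,\dots,Y_k$ be the components of $H-Z$ that contain a terminal, so $k\le b$.

By planarity, two terminals of $Y_i$ cannot be separated on the circle by two terminals of $Z$. One of the two arcs between them therefore avoids $Z$, and the edges along the circle place that whole arc in $Y_i$. Thus $I_i=X\setminus Y_i$ is an interval. Every arc leaving $Y_i$ enters $Z$, so
$$\sum_iF_t(I_i)\le\sum_ic(V(H)\setminus Y_i)\le c(Z).$$

Let $U_i$ be $(t',I_i)$-optimal, and let $U=\bigcap_iU_i$, with $U=V(H)$ if $k=0$. Then $U\cap X=Z\cap X$. By Lemma 8,
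$$c_{t'}(U)\le\sum_ic_{t'}(U_i)<c(Z)+b\eta.$$
The terminals of $U\cup(T\setminus Z)$ are exactly $\sigma$. Hence
$$F_{t'}(\sigma)\le c_{t'}(U)+c(T\setminus Z)<c(T)+\gamma=F_t(\sigma)+\gamma.\qquad\square$$

We can now state the structural theorem.

**Theorem 1.** *Let $Q$ be a piece with $b$ boundary edges. The sinks outside $Q$ have $O(b^{12}K^4)$ distinct signatures. If $t$ and $t'$ have the same signature, then $|\bar\lambda(s,t)-\bar\lambda(s,t')|\le\gamma$ for every $s\in Q$. For $\gamma=1$ the two values are equal.*

*Proof.* The count is Lemma 7. By (1) and Lemma 9, the integers $\min\{\lambda(s,t),\mu\}$ and $\min\{\lambda(s,t'),\mu\}$ differ by less than $\gamma$. Contracting $Q$ cannot decrease a flow value, so $\bar\lambda(s,t)\le\mu$. It follows that $\bar\lambda(s,t)$ is $\min\{\lambda(s,t),\mu\}$ rounded down to a multiple of $\gamma$. The same holds for $t'$. □

### 3.4 The Oracle

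Recall that $\mathcal P_j$ consists of $O(n/r)$ pieces, each with at most $r$ vertices and $O(\sqrt r)$ boundary edges.

Algorithm BuildOracle($K,\gamma$). For every $Q\in\mathcal P_j$:

1. Store $\bar\lambda(s,t)$ for all distinct $s,t\in Q$.
2. Compute the signature of every $t\notin Q$. Group the sinks with equal signatures into classes, and store the class of each sink.
3. Choose a representative $t'$ in every class, and store $\bar\lambda(s,t')$ for all $s\in Q$.

To answer a query $(s,t)$, look up the piece $Q$ containing $s$. If $t\in Q$, return the value from step 1. Otherwise return the value stored for $s$ and the class of $t$. This takes constant time. By Theorem 1, the oracle occupies $O(n^2/r+nr^6K^4)$ words.

## 4 An Efficient Implementation

The difficulty lies in step 2. It involves $\Theta(n^2/r)$ pairs $(Q,t)$, so we must spend polynomially less than $r$ time on each. We do this by sharing DDGs among nearby sinks. Every DDG below is computed for each of the $K+1$ values $\nu\in M$.

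### 4.1 Flows Along the Decomposition

Choose a reference vertex in every piece of the decomposition. For a child $A$ of $A'$, fix a path inside $A'$ from the reference vertex of $A$ to that of $A'$. Let $\psi_A$ be the flow assignment that sends one unit along the concatenation of these paths, from the reference vertex of $A$ to that of $V$. Its value on any arc can be looked up in $\tilde O(1)$ time.

For disjoint pieces $A$ and $B$, the *$\nu$-lengths of $(A,B)$* are the dual lengths $c-\nu(\psi_A-\psi_B)$. By Fact 1, $\lambda(s,t)\ge\nu$ if and only if the $\nu$-lengths of $(\{s\},\{t\})$ admit no negative cycle.

If $A$ is a descendant of $A'$, then $\psi_A-\psi_{A'}$ is nonzero only on inner edges of $A'$. This has two consequences.

- Replacing a piece by a descendant changes the lengths only on the inner edges of that piece.
- If $B$ is disjoint from $A'$, then on the inner edges of $A'$ the assignment $\psi_B$ depends only on the highest ancestor of $B$ that is disjoint from $A'$. There are $O(\log n)$ possibilities for this ancestor.

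For a descendant $A$ of $A'$, a *shell* of $(A',A)$ is the DDG on $N(A')\cup N(A)$ of the edges that are inner to $A'$ but not to $A$. Its lengths are the $\nu$-lengths of $(A,B)$ or of $(B,A)$, for some $B$ disjoint from $A'$. By the second consequence, each pair $(A',A)$ has $O(K\log n)$ shells.

We compute directly all shells in which $A$ is a child of $A'$, and all shells in which $A'\in\mathcal P_j$ and $A$ is a single vertex. A shell with $A'\in\mathcal P_i$ costs $\tilde O(R_i^{3/2})$ time, so the total is $\tilde O(Kn^{3/2}+Knr^{3/2})$.

### 4.2 Pairs of Pieces

For disjoint pieces $A$ and $B$, let $\mathrm{Out}_\nu(A,B)$ be the DDG on $N(A)\cup N(B)$ of the edges inner to neither piece, under the $\nu$-lengths of $(A,B)$.

**Lemma 10.** *The graphs $\mathrm{Out}_\nu(A,B)$, for all $\nu\in M$ and all distinct $A,B\in\mathcal P_j$, can be computed in $\tilde O(Kn^2/\sqrt r)$ time.*

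*Proof.* We treat the levels $i=L-1,\dots,j$ in turn. Let $A,B\in\mathcal P_i$ be distinct, with parents $A'$ and $B'$.

There are $O(n/R_i)$ pairs with $A'=B'$. For each of them we compute the DDG directly in $\tilde O(n\sqrt{R_i})$ time.

For each of the other $O(n^2/R_i^2)$ pairs, we start from $\mathrm{Out}_\nu(A',B')$ and glue on the appropriate shells of $(A',A)$ and $(B',B)$. By Lemma 2, this takes $O(R_i^{3/2})$ time.

Level $i$ thus costs $\tilde O(Kn^2/\sqrt{R_i})$, and these bounds form a geometric series. □

Next we contract the piece containing the source, and continue to refine only the piece containing the sink. For $Q\in\mathcal P_j$, distances in the dual of $G/Q$ are obtained from the dual of $G$ as follows. Remove the arcs dual to the contracted spanning tree, and give length zero to the arcs dual to the other inner edges of $Q$. With this modification, let $\mathrm{Con}_\nu(Q,B)$ be the DDG on $N(Q)\cup N(B)$ of all edges not inner to $B$, under the $\nu$-lengths of $(Q,B)$.

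**Lemma 11.** *The graphs $\mathrm{Con}_\nu(Q,P)$, for all $\nu\in M$, all $Q\in\mathcal P_j$ and all $P\in\mathcal P_0$ disjoint from $Q$, can be computed in $\tilde O(Kn^2/\sqrt\rho)$ time.*

*Proof.* For $B\in\mathcal P_j$, glue the DDG of the modified inner edges of $Q$ to $\mathrm{Out}_\nu(Q,B)$. This takes $O(r^{3/2})$ time per pair, and $O(Kn^2/\sqrt r)$ in total.

For $B\in\mathcal P_i$ with $i<j$ and parent $B'$, glue a shell of $(B',B)$ to $\mathrm{Con}_\nu(Q,B')$. Since $|N(B')|=O(\sqrt{R_i})$, Lemma 2 bounds the time by $O(r\sqrt{R_i})$. There are $O(n^2/(rR_i))$ such pairs $(Q,B)$, so level $i$ costs $O(Kn^2/\sqrt{R_i})$. The term $i=0$ dominates the sum. □

### 4.3 Computing Signatures

**Lemma 12.** *Given the graphs of Lemma 11, the signature of a sink $t$ with respect to $Q\in\mathcal P_j$ can be computed in $\tilde O(K\rho^{3/2}+\rho\sqrt r)$ time.*

*Proof.* Let $P\in\mathcal P_0$ contain $t$. The restriction $\varphi$ of $\psi_Q-\psi_{\{t\}}$ to $G/Q$ sends one unit from $z$ to $t$. Write $d_\nu$ for the distance in the dual of $G/Q$ under the lengths $c-\nu\varphi$.

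For each $\nu\in M$, restrict $\mathrm{Con}_\nu(Q,P)$ to $N(P)$ and glue on a shell of $(P,\{t\})$. In $O(\rho^{3/2})$ time this either reveals a negative cycle or gives $d_\nu$ between all faces of $N(P)$. By Fact 1, we thereby learn $\mu_t$.

Now let $\nu\le\mu_t$, and let $\Delta$ denote the distances in $\mathrm{Con}_\nu(Q,P)$. A dual path that uses an inner edge of $P$ must pass through $N(P)$ before and after doing so. Hence, for $u,v\in N(Q)$,
$$d_\nu(u,v)=\min\Bigl\{\Delta(u,v),\ \min_{u',v'\in N(P)}\bigl(\Delta(u,u')+d_\nu(u',v')+\Delta(v',v)\bigr)\Bigr\}.$$
This can be evaluated in $O(\rho)$ time.

We next express gains through such distances. Define
$$p_\nu(\sigma)=\min_{T\cap X=\sigma}\bigl(c(T)-\nu\cdot[t\in T]\bigr),$$
so that $g_t=p_0-p_{\mu_t}$. The function $p_\nu$ is submodular, with $p_\nu(\emptyset)=0$ and $p_\nu(X)=-\nu$.

Consider the feasible flows of value $\nu$ from $z$ to $t$ in $G/Q$. For such a flow, let $w\in\mathbb R^X$ list the net flow into $z$ along each boundary edge. Gale's theorem [8] says that prescribed net inflows of total zero can be met if and only if no vertex set requires more than its entering capacity. So the possible vectors $w$ are exactly those with $w(X)=-\nu$ and $w(\sigma)\le p_\nu(\sigma)$ for all $\sigma$. This is the base polytope of $p_\nu$, and on it the maximum of $w(I)$ equals $p_\nu(I)$ [3].

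For an interval $I$, write the flow as in Fact 1 with $f_0=\nu\varphi$, and sum it over the edges of $I$. The potential differences telescope, giving $w(I)=\nu\varphi(I)+\pi(v)-\pi(u)$. Here $\varphi(I)$ is the net flow of $\varphi$ into $z$ along $I$, and $u,v\in N(Q)$ are the two faces flanking $I$, in the appropriate order. Maximizing yields
$$p_\nu(I)=\nu\varphi(I)+d_\nu(u,v).$$

After computing prefix sums of $\varphi$ around $z$, we can therefore evaluate any gain $g_t(I)$ in $O(\rho)$ time. For each of the $2b=O(\sqrt r)$ midpoints, a binary search finds the critical interval, if there is one, with $O(\log r)$ evaluations. □

### 4.4 Filling the Tables

A value $\bar\lambda(s,t)$ is found by binary search over $\nu\in M$, with one negative cycle test for each value tried.

In step 3 of BuildOracle, let $B\in\mathcal P_j$ contain the representative $t'$. To perform a test, we glue shells of $(Q,\{s\})$ and $(B,\{t'\})$ to $\mathrm{Out}_\nu(Q,B)$, in $O(r^{3/2})$ time. Each piece has $O(r^6K^4)$ classes, so step 3 takes $\tilde O(nr^{15/2}K^4)$ time in total.

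In step 1, we route $\nu$ units from $s$ to $t$ along a path inside $Q$. The lengths of the edges not inner to $Q$ are then just the capacities. We compute their DDG on $N(Q)$ once per piece, in $\tilde O(n\sqrt r)$ time. A test is a run of the Bellman-Ford algorithm on this DDG together with the arcs dual to the inner edges of $Q$, and takes $O(r^2)$ time. So step 1 takes $\tilde O(n^2/\sqrt r+nr^3)$ time in total.

**Theorem 2.** *For all integers $\gamma=n^{O(1)}$ and $K=O(n^{1/96})$, an oracle of size $O(n^{15/8})$ can be built deterministically in $\tilde O(Kn^{2-1/48})$ time. Given $(s,t)$, it returns in constant time a number that differs from $\min\{\lambda(s,t),K\gamma\}$ by less than $2\gamma$. For $\gamma=1$ it returns $\min\{\lambda(s,t),K\}$ exactly.*

*Proof.* By Theorem 1, the answer is within $\gamma$ of $\bar\lambda(s,t)$, and equals it when $\gamma=1$. The value $\bar\lambda(s,t)$ is in turn less than $\gamma$ away from $\min\{\lambda(s,t),K\gamma\}$.

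Signatures have length $O(\sqrt r)$, so sorting them into classes costs less than computing them. Adding the bounds of this section gives a construction time of
$$\tilde O\Bigl(Kn^{3/2}+Knr^{3/2}+nr^3+\frac{Kn^2}{\sqrt\rho}+\frac{n^2}{r}\bigl(K\rho^{3/2}+\rho\sqrt r\bigr)+nr^{15/2}K^4\Bigr).$$
With $\rho=\Theta(n^{1/24})$, $r=\Theta(n^{1/8})$ and $K=O(n^{1/96})$, every term is $O(Kn^{2-1/48})$. The size is $O(n^2/r+nr^6K^4)=O(n^{15/8})$. □

## 5 Exact and Approximate Values

Theorem 2 is exact for small flow values. When the capacities are small, few sources can send a large flow, and these can be treated one at a time.

**Theorem 3.** *Let $G$ be a planar $n$-vertex digraph whose capacities are nonnegative integers with sum $C=n^{O(1)}$. After deterministic preprocessing in $\tilde O(n^{2-1/96}+Cn^{1-1/96})$ time, the exact max $st$-flow value can be returned in $O(1)$ time for every pair $(s,t)$. For unit capacities the preprocessing takes $O(n^{1.99})$ time.*

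*Proof.* Apply Theorem 2 with $\gamma=1$ and $K=\lceil n^{1/96}\rceil$. This answers every query whose source has outgoing capacity at most $K$ in the input graph. There are at most $C/K$ other sources. For each of them, compute and store the values to all sinks with the $O(n\log^3n)$ time algorithm of [13]. For unit capacities, $C=O(n)$. □

If the capacities are integers no larger than $n^{0.01}$, then $C=O(n^{1.01})$ and the preprocessing is still truly subquadratic. Querying every pair then gives all max flow values in optimal $O(n^2)$ time. In particular, this holds for the arc connectivities of any planar digraph.

For larger capacities, we run Theorem 2 at a constant number of scales.

**Theorem 4.** *Let $G$ be a planar $n$-vertex digraph with polynomially bounded integer capacities. An oracle of size $O(n^{15/8})$ can be built deterministically in $\tilde O(n^{2-1/96})$ time. For every pair $(s,t)$ it returns, in $O(1)$ time, a number within $n^{-1/192}\lambda(s,t)$ of $\lambda(s,t)$. The answer is exact if $\lambda(s,t)\le n^{1/96}$.*

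*Proof.* Let $\kappa=\lceil n^{1/192}\rceil$ and $K=2\kappa^2+4$. Apply Theorem 2 with $\gamma_i=\kappa^i$ for $i=0,1,\dots$, stopping once $(K-4)\gamma_i$ is at least the total capacity. This builds $O(1)$ oracles.

On a query, let $a_i$ be the answer of the $i$-th oracle, and write $\lambda=\lambda(s,t)$. Return $a_i$ for the first $i$ with $a_i\le(K-2)\gamma_i$. The last oracle always satisfies this condition. The condition implies $\lambda<K\gamma_i$, so $|a_i-\lambda|<2\gamma_i$, and $a_i=\lambda$ if $i=0$.

If $i>0$, then $a_{i-1}>(K-2)\gamma_{i-1}$, and therefore $\lambda>(K-4)\gamma_{i-1}=2\kappa\gamma_i$. So the error is less than $\lambda/\kappa$. Moreover, this case arises only when $\lambda>2\kappa^2\ge n^{1/96}$. □

## 6 Concluding Remarks

A planar digraph can have quadratically many distinct max flow values, yet constant-time access to them does not require quadratic preprocessing. We proved this exactly for small integer capacities, and up to a polynomially small relative error for all polynomially bounded ones.

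The main remaining question is whether exact constant-time queries are possible for large capacities. Our number of classes grows polynomially with the precision $K$, so the method gives no saving once $K$ approaches $n$. We have not optimized the exponents, and we do not know whether near-linear preprocessing suffices, even for unit capacities. It would also be interesting to extend Theorem 1 to minor-free digraphs, where intervals and winding numbers are not available.
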